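\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Interior $C^2$ estimate for concave equations]{Interior $C^2$ estimate for concave equations without uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the ellipticity of a concave equation $F(D^2u)=f$ may degenerate before interior regularity is lost. Suppose that the normalized ellipticity is at least $\phi(t)$ in the directions where $D^2u$ has eigenvalue $t$. If $\int^\infty (t\phi(t))^{1/\beta}dt=\infty$, then every viscosity solution with $f\in C^{0,\beta}$ is classical and satisfies an explicit Hessian bound. If the integral converges, there are singular solutions. No symmetry, smoothness or algebraic structure of $F$ is assumed. When only the ellipticity ratio is controlled, by $|D^2u|^\gamma$, we show that $C^{1,1-2/\gamma}$ is the exact threshold for regularity. For the equations $\sigma_k/\sigma_l=f$, these results account for the dichotomy between $k-l\leq 2$ and $k-l\geq 3$, and show that in the second range the known singular solutions have the best possible H\"older exponent.
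\end{abstract}

\maketitle

\section{Introduction}

This paper asks which concave elliptic equations
\begin{align}\label{eq}
F(D^2u)=f(x)\quad\text{in}\quad B_1\subset\mathbb{R}^n,\quad n\geq 2,
\end{align}
keep their interior $C^2$ estimate when uniform ellipticity is dropped. We find the sharp condition on the rate at which the ellipticity degenerates.

The following assumptions are in force throughout. Let $\mathcal{S}$ be the space of real symmetric $n\times n$ matrices, and let $\Gamma\subset\mathcal{S}$ be an open convex set which is stable under addition of nonnegative matrices. The operator $F$ is concave and nondecreasing on $\Gamma$, and $F=-\infty$ outside $\Gamma$. The function $f$ is continuous, with values in a compact interval $J\subset F(\Gamma)$, and $K_a=\{F\geq a\}$ is closed in $\mathcal{S}$ for $a\in J$. We write $F'(M)$ for the gradient of $F$, or for a chosen supergradient where $F$ is not differentiable, and we assume
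\begin{align}\label{H0}
\tr F'(M)\geq 1\quad\text{whenever}\quad F(M)\in J.
\end{align}
If $F$ is homogeneous of degree one and $F(I)>0$, this is only a normalization.

Let $\phi:\mathbb{R}\to(0,1]$ be continuous and nonincreasing. If $M$ has eigenvalues $\lambda_1\geq\cdots\geq\lambda_n$, then $\phi(M)$ denotes the matrix with the same eigenvectors and with eigenvalues $\phi(\lambda_i)$. Our structure condition is
\begin{align}\label{H1}
F'(M)\geq \big(\tr F'(M)\big)\,\phi(M)\quad\text{whenever}\quad F(M)\in J.
\end{align}
For a symmetric function of the eigenvalues it reads $F_i\geq\phi(\lambda_i)\sum_jF_j$. A constant $\phi$ corresponds to uniform ellipticity.

\medskip

Our main result is an interior $C^2$ estimate.

\begin{theo}\label{Main}
Let $0<\beta\leq 1$. Suppose that \eqref{H1} holds and that
\begin{align}\label{div}
\int_1^\infty \big(t\phi(t)\big)^{1/\beta}\,dt=\infty.
\end{align}
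Let $f\in C^{0,\beta}(\overline B_1)$ and let $u\in C(\overline B_1)$ be a viscosity solution of \eqref{eq}. Then $u\in C^2(B_1)$, $D^2u$ is locally H\"older continuous, and
\begin{align}\label{est}
\int_0^{\lambda_1^+(D^2u(x))}\big(t\phi(t)\big)^{1/\beta}\,dt\leq C\big(\osc_{B_1} u+[f]_{C^{0,\beta}(B_1)}\big)^{1+1/\beta},\quad x\in B_{1/2},
\end{align}
where $C$ depends only on $\beta$ and $\phi(0)$.
\end{theo}

The upper bound for $D^2u$ implies a lower bound, see Lemma \ref{EK}. Condition \eqref{div} cannot be weakened.

\begin{theo}\label{Singular}
Let $0<\beta\leq 1$ and suppose that the integral in \eqref{div} converges. Then there are a rotation invariant operator $F$, satisfying \eqref{H1} with $\phi/n$ in place of $\phi$, and a function $f\in C^{0,\beta}(\overline B_1)$, such that \eqref{eq} has a $C^1$ viscosity solution which is not $C^{1,1}$ near the origin.
\end{theo}

For $\phi(t)=c(1+t^+)^{-\gamma}$, the two theorems say that Schauder theory with $C^{0,\beta}$ data holds for the class \eqref{H1} if and only if
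\begin{align*}
\gamma\leq 1+\beta,
\end{align*}
in every dimension.

For more degenerate equations, we find the regularity above which a solution cannot be singular. Here we need only a bound for the ellipticity ratio:
\begin{align}\label{H2}
F'(M)\geq \kappa\,\big(1+\lambda_1^+(M)\big)^{-\gamma}\big(\tr F'(M)\big)\,I\quad\text{whenever}\quad F(M)\in J.
\end{align}

\begin{theo}\label{Threshold}
Suppose that \eqref{H2} holds with $\kappa>0$ and $\gamma\geq 2$, and put $\alpha=1-\frac2\gamma$. Let $f\in C^{1,\alpha}(B_1)$, or merely Lipschitz if $\gamma=2$. Let $u\in C^1(B_1)$ be a viscosity solution of \eqref{eq} such that, locally uniformly in $B_1$,
\begin{align}\label{little}
|Du(x)-Du(y)|=o(|x-y|^\alpha)\quad\text{as}\quad |x-y|\to0.
\end{align}
Then $u\in C^2(B_1)$ and $D^2u$ is locally H\"older continuous.
\end{theo}

For no $\gamma>2$ can $o$ be replaced by $O$, see Remark \ref{sharp}. Hessian quotient equations satisfy \eqref{H1} with $\phi(t)=c(1+t^+)^{-2}$ if $k-l\leq2$, and \eqref{H2} with $\gamma=k-l$ if $k-l\geq 2$. This gives the following statement.

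\begin{coro}\label{Quotient}
Let $0\leq l<k\leq n$, let $f\in C(\overline B_1)$ be positive, and let $u\in C(\overline B_1)$ be a $k$-admissible viscosity solution of $\left(\frac{\sigma_k}{\sigma_l}\right)(D^2u)=f$.
\begin{enumerate}
\item If $k-l\leq 2$ and $f$ is log-Lipschitz, then $u\in C^2(B_1)$. If $f$ is Lipschitz, then, with $C=C(n,\min f)$,
\begin{align*}
|D^2u(0)|\leq C\exp\big(C(\osc u+\|Df\|_{L^\infty})^2\big).
\end{align*}
\item If $k-l\geq 3$, $\alpha=1-\frac{2}{k-l}$, $f\in C^{1,\alpha}$ and \eqref{little} holds, then $u\in C^2(B_1)$.
\end{enumerate}
Statement (2) also holds for $\left(\frac{\sigma_k}{\sigma_l}\right)(u_{i\bar j})=f$ in $\mathbb{C}^n$, for all $l<k$, with $\alpha=0$ when $k-l\leq2$.
\end{coro}

The singular solutions of Lu \cite[Section 7]{Lu} belong to $C^{1,1-2/(k-l)}$, so (2) is optimal.

\begin{rema}
Condition \eqref{div} is necessary and sufficient for the class of operators defined by $\phi$. An individual operator may do better. For instance, $\sigma_2$ tolerates H\"older data \cite{CZZ}, which does not follow from Theorem \ref{Main}. Proposition \ref{Ray} gives a necessary condition for each single operator. Our singular solutions have nonconstant $f$, and we do not claim that \eqref{div} with $\beta=1$ is necessary for constant $f$. Finally, \eqref{H1} with $\phi(t)=c(1+t^+)^{-2}$ cannot be replaced by \eqref{H2} with $\gamma=2$, because of the Lipschitz solution $|z_1|(1+|z_2|^2)$ of the complex Monge-Amp\`ere equation \cite{B}.
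\end{rema}

For uniformly elliptic concave equations, interior regularity is due to Evans, Krylov and Caffarelli, see \cite{CC}. Beyond that class, the problem has largely been studied one operator at a time. Heinz \cite{H} proved the estimate for the Monge-Amp\`ere equation in the plane. Pogorelov \cite{P} and Urbas \cite{U90} showed that it fails for $\sigma_k$ with $k\geq3$. For $\sigma_2$, it was obtained by Warren and Yuan \cite{WY} for $n=3$, by Shankar and Yuan \cite{SY} for $n=4$, and by Li and Wu \cite{LW1} for all $n$. Chen, Zhou and Zhu \cite{CZZ} then treated H\"older data.

For Hessian quotients, Lu \cite{Lu} proved the estimate for $\sigma_n/\sigma_{n-1}$ and $\sigma_n/\sigma_{n-2}$, and disproved it for $k-l\geq3$. The other cases with $k-l\leq 2$ were settled for convex and semiconvex solutions, see \cite{LW2,DZ} and the references there. For admissible solutions with constant $f$, they were settled by Qiu and Yan \cite{QY} and by Li and Wu \cite{LW3}. The last work extends to a class of rotation invariant equations. It uses compactness, together with inequalities which amount to \eqref{H1} with $\phi(t)=c(1+t^+)^{-2}$. Ji and Liang \cite{JL} treated semiconvex solutions of $\sigma_2/\sigma_1=f$ with Lipschitz $f$, and gave one-dimensional counterexamples for H\"older $f$. Our singular solutions are of the same kind.

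Regularity above the Pogorelov exponent was proved by Urbas \cite{U01} for $\sigma_k$, by Lu and Tsai \cite{LuT} for $\sigma_n/\sigma_l$, and by Deng, Hu, Huang, Liu, Sheng and Zhang \cite{DHH} for the complex Monge-Amp\`ere equation, where H\"older data are allowed. Jin, Liu and Zhang \cite{JLZ} studied the real and complex $k$-Hessian equations at the critical exponent. For gradient regularity in variational problems, the sharp growth rate of the ellipticity ratio in Schauder theory was found by De Filippis and Mingione \cite{DM}. Theorems \ref{Main} and \ref{Singular} answer the corresponding question for second derivatives.

\medskip

We apply the maximum principle to a function of three collinear points, made of a weighted difference quotient, a concave profile and a cutoff. Hung, Liu and Trudinger \cite{HLT} introduced a test function of this form to prove interior estimates for quadratic Hessian equations. Related ideas appear in the work of Korevaar \cite{K}, Ishii and Lions \cite{IL}, and Alvarez, Lasry and Lions \cite{ALL}.

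Three further observations lead to the general theorems. First, sliding the middle point along the segment adds a matrix of rank one to the Hessian. Its effect on $F$ is bounded below by an integral of $\phi$, whatever the other eigenvalues are. This takes the place of all algebraic information about $F$. Second, the profile can be obtained from the one-dimensional model equation, and this gives the exact condition \eqref{div}. Third, the average of the two outer Hessians can be split so that one part is bounded above, which lets us use \eqref{H2}. The equation is never differentiated.

\medskip

Section 2 contains preliminary lemmas. In Section 3 we prove the rank one inequality and a gradient estimate, and in Section 4 the three-point inequality. Theorems \ref{Main} and \ref{Threshold} are proved in Section 5. Section 6 deals with Hessian quotients and with examples which have no symmetry. Singular solutions are constructed in Section 7.

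\section{Preliminaries}

A continuous function $u$ is a viscosity solution of \eqref{eq} if $F(D^2\varphi(x))\geq f(x)$ whenever $\varphi\in C^2$ touches $u$ from above at $x$, and $F(D^2\varphi(x))\leq f(x)$ whenever $\varphi\in C^2$ touches $u$ from below at $x$. The rescaling $\rho^{-2}u(x_1+\rho x)$ does not change $F$, so it is enough to prove regularity in $B_{1/2}$.

Let $\Phi$ be the primitive of $\phi$ with $\Phi(0)=0$. It is concave and increasing. We recall that $M\mapsto\tr\Phi(M)$ is then concave, with gradient $\phi(M)$.

We first put the ellipticity conditions in integrated form.

\begin{lemm}\label{Gain}
Let $a,a'\in J$, $M\in K_a$ and $P\geq0$.
\begin{enumerate}
\item If $X\in\mathcal{S}$, $X-bI\in K_a$ and $F(X-\rho I)\leq a'$, then $b\leq\rho+(a'-a)^+$.
\item Under \eqref{H1}, $M+P-bI\in K_a$ for $b=\tr\Phi(M+P)-\tr\Phi(M)$.
\item Under \eqref{H2}, $M+P-bI\in K_a$ for $b=\kappa\,(1+\lambda_1^+(M+P))^{-\gamma}\tr P$.
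\end{enumerate}
\end{lemm}

\begin{proof}
For (1), we may assume $b>\rho$. Then $a\leq F(X-\rho I)\leq a'$, so \eqref{H0} applies at $X-\rho I$. By concavity, $a\leq F(X-bI)\leq a'-(b-\rho)$.

For (2) and (3), choose $M_*$ with $F(M_*)=a$. Then $K_a$ lies in the half space $\{X:\tr(F'(M_*)(X-M_*))\geq0\}$. Hence, for $0\leq\tau\leq 1$,
\begin{align*}
b(\tau)=\max\{b: M+\tau P-bI\in K_a\}
\end{align*}
is finite and nonnegative. The matrix $M_\tau=M+\tau P-b(\tau)I$ belongs to $\partial K_a\subset\Gamma$, so $F(M_\tau)=a$. For $\tau'<\tau$, concavity gives $\tr(F'(M_\tau)(M_{\tau'}-M_\tau))\geq0$, that is,
\begin{align*}
\frac{b(\tau)-b(\tau')}{\tau-\tau'}\geq \frac{\tr(F'(M_\tau)P)}{\tr F'(M_\tau)}.
\end{align*}
Since $b(\tau)\geq0$, we have $\phi(M_\tau)\geq\phi(M+\tau P)$. Under \eqref{H1}, the right side is therefore at least $\tr(\phi(M+\tau P)P)=\frac{d}{d\tau}\tr\Phi(M+\tau P)$. Passing to the limit in Riemann sums proves (2). For (3), we use $\lambda_1(M_\tau)\leq\lambda_1(M+P)$ instead.
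\end{proof}

Concavity allows us to approximate a solution by smooth subsolutions.

\begin{lemm}\label{Smooth}
Let $u$ be a viscosity solution of \eqref{eq}, let $R<1$ and let $\eta>0$. There is a smooth function $v$ such that $u-\eta<v<u$ and $F(D^2v)\geq f$ on $\overline B_R$.
\end{lemm}

\begin{proof}
The sup-convolution $u^\varepsilon$ is semiconvex and converges locally uniformly to $u$. At almost every $x$ near $\overline B_R$, its Hessian belongs to $K_{f(x')}$ for some $x'$ with $|x'-x|\leq C\sqrt\varepsilon$, see \cite[Chapter 5]{CC}. The singular part of its distributional Hessian is nonnegative.

Let $w$ be the mollification of $u^\varepsilon$ at scale $\varepsilon$. The sets $K_a$ are closed, convex and stable under addition of nonnegative matrices. Thus $D^2w(x)\in K_{a(x)}$, where $a(x)$ is the minimum of $f$ on the closed ball of radius $C\sqrt\varepsilon+\varepsilon$ about $x$. Let $\tau=\varepsilon+\sup_{\overline B_R}(f-a)$, which tends to zero with $\varepsilon$. By Lemma \ref{Gain}(1), $F(D^2w+\tau I)>f$. Hence $v=w+\frac\tau2|x|^2-\frac\eta2$ works for small $\varepsilon$.
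\end{proof}

The last lemma reduces our theorems to an upper bound for the Hessian.

\begin{lemm}\label{EK}
Assume \eqref{H1} or \eqref{H2}, and let $f$ be H\"older continuous. Let $u$ be a viscosity solution of \eqref{eq} such that $u-\frac T2|x|^2$ is concave in $B_{1/2}$, where $T\geq0$. Then $|D^2u|\leq C(F,J)(1+T)$ in $B_{1/2}$, and $u\in C^{2,\delta}_{loc}(B_{1/2})$ for some $\delta>0$.
\end{lemm}

\begin{proof}
Choose $M_*$ with $F(M_*)=\min J$, and let $A_*=F'(M_*)$, which is positive definite. By Lemma \ref{Smooth}, $\tr(A_*D^2u)\geq\tr(A_*M_*)$ in the sense of distributions. Together with $D^2u\leq TI$, this gives $|D^2u|\leq T':=C(1+T)$. In particular, $F(D^2u)=f$ almost everywhere.

The set $E=\{N: F(N)\in J,\ |N|\leq T'\}$ is a compact subset of $\Gamma$. On it, $F'$ is bounded and uniformly positive definite. The operator
\begin{align*}
\widetilde F(M)=\inf_{N\in E}\big\{F(N)+\tr\big(F'(N)(M-N)\big)\big\}
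\end{align*}
is therefore concave and uniformly elliptic on $\mathcal{S}$, and it agrees with $F$ on $E$. So $u$ is a $W^{2,\infty}$ solution, hence a viscosity solution, of $\widetilde F(D^2u)=f$. The theorems of Evans, Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} give $u\in C^{2,\delta}_{loc}$.
\end{proof}

\section{Rank one inequality}

The following lemma contains all the linear algebra needed for Theorem \ref{Main}.

\begin{lemm}\label{Rank}
Let $M\in\mathcal{S}$, $|e|=1$ and $\<Me,e\>\leq p<q$. Define
\begin{align}\label{P}
z=qe-Me,\quad Z=\<z,e\>,\quad P=\frac{z\otimes z}{Z}.
\end{align}
Then $\tr P\geq Z\geq q-p$, and for $0\leq\theta\leq1$,
\begin{align*}
\tr\Phi(M+\theta P)-\tr\Phi(M)\geq\theta\int_p^q\phi.
\end{align*}
\end{lemm}

\begin{proof}
We have $Z=q-\<Me,e\>\geq q-p$ and $\tr P=|z|^2/Z\geq Z$. Moreover, $(M+P)e=qe$, so there is an orthonormal basis $e,w_2,\dots,w_n$ of eigenvectors of $M+P$. By Jensen's inequality, $\<\Phi(M)w,w\>\leq\Phi(\<Mw,w\>)$ for every unit vector $w$. As $\Phi$ is increasing and $P\geq0$,
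\begin{align*}
\tr\Phi(M)\leq\Phi(p)+\sum_{i\geq 2}\Phi\big(\<(M+P)w_i,w_i\>\big)=\Phi(p)-\Phi(q)+\tr\Phi(M+P).
\end{align*}
This is the case $\theta=1$. The other cases follow from the concavity of $\tr\Phi$.
\end{proof}

As a first application we prove a gradient estimate, by the method of \cite{IL}. From now on, $r=\frac1{10}$.

\begin{lemm}\label{Gradient}
Assume \eqref{H1}, and let $u\in C(\overline B_1)$ be a viscosity solution of \eqref{eq}. Then $u$ is Lipschitz in $B_{3/4}$ with constant $C(\osc u+\osc f)/\phi(0)$, where $C$ is an absolute constant.
\end{lemm}

\begin{proof}
Fix $x_0\in B_{3/4}$. Let $A=r^{-2}\osc u$, take any $m>(2A+\osc f)/\phi(0)$, and put $\psi(s)=(m+A)rs-\frac m2s^2$. It suffices to prove that
\begin{align}\label{lip}
u(y)-u(x)\leq\psi(|y-x|)+A|x-x_0|^2\quad\text{for}\quad |x-x_0|\leq r,\ |y-x|\leq r,
\end{align}
and then to set $x=x_0$.

Inequality \eqref{lip} holds if $|x-x_0|=r$, if $|y-x|=r$, or if $y=x$. Suppose it fails elsewhere. For a suitable $v$ from Lemma \ref{Smooth}, the function
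\begin{align*}
v(y)-u(x)-\psi(|y-x|)-A|x-x_0|^2
\end{align*}
has a positive maximum at a point with $|x-x_0|<r$ and $0<s=|y-x|<r$. Let $e=(y-x)/s$ and $M=D^2v(y)$. Moving $y$ along $e$ gives $\<Me,e\>\leq-m$.

Define $z,Z,P$ by \eqref{P} with $p=-m$ and $q=0$. Up to a constant, the function
\begin{align*}
\varphi(x+\zeta)=v(y+\zeta+\tau e)-\psi(s+\tau)-A|x+\zeta-x_0|^2,\quad \tau=-\frac{\<z,\zeta\>}{Z},
\end{align*}
touches $u$ from below at $x$. Since $Me=-z$ and $\<Me,e\>=-Z$,
\begin{align*}
D^2\varphi(x)=M+2P+\frac{m-Z}{Z}P-2AI\geq M+P-2AI.
\end{align*}
So $F(M+P-2AI)\leq f(x)$, while $F(M)\geq f(y)$. Lemmas \ref{Gain} and \ref{Rank} give
\begin{align*}
m\phi(0)\leq\int_{-m}^0\phi\leq 2A+\osc f,
\end{align*}
contrary to the choice of $m$.
\end{proof}

\section{Three-point inequality}

A \emph{triple} is $(y_1,y_2,t)$ with $y_1\neq y_2$ and $0<t<1$. For a triple we always write
\begin{align*}
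x=ty_1+(1-t)y_2,\quad s=|y_1-y_2|,\quad e=\frac{y_1-y_2}{s}.
\end{align*}
Given the solution $u$ and another function $v$, define
\begin{align*}
Q_v=\frac{tv(y_1)+(1-t)v(y_2)-u(x)}{t(1-t)s}.
\end{align*}
In particular,
\begin{align*}
Q_u=\frac{u(y_1)-u(x)}{|y_1-x|}-\frac{u(x)-u(y_2)}{|x-y_2|}
\end{align*}
is the difference of the slopes of two adjacent secants. If $Q_u\leq\frac T2s$ for all sufficiently short triples with $x\in B_{1/2}$, then $u-\frac T2|x|^2$ is concave in $B_{1/2}$.

Fix $x_0\in B_{1/2}$, $0<s_0\leq r$, $0\leq\alpha<1$ and $A>0$. Let $g\in C^1[0,s_0]$ be concave, with $g(s)>sg'(s)$ for $s>0$. We compare $Q_u$ with
\begin{align}\label{G}
G(s,x)=g(s)+As^\alpha|x-x_0|^2
\end{align}
on the set of triples with $|x-x_0|\leq r$ and $s\leq s_0$. All their points lie in $B_{3/4}$.

\begin{lemm}\label{Three}
Let $u$ be a viscosity solution of \eqref{eq} which is Lipschitz in $B_{3/4}$. Suppose that $Q_u\leq G$ when $|x-x_0|=r$ or $s=s_0$, but that $Q_u>G$ for some triple. Then there are a triple, a number $m$ with $G<ms\leq Q_u$, and matrices $M_1,M_2$ with $F(M_i)\geq f(y_i)$, which have the following properties. Put
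\begin{align*}
p=2G_s,\quad q=G_s+m,\quad M=tM_1+(1-t)M_2,\quad N=(1-t)M_1+tM_2.
\end{align*}
Then $\<Me,e\>\leq p<q$ and $N\leq qI$. Moreover, with $P$ as in \eqref{P},
\begin{align}\label{key}
F\left(M+\frac\theta2P-\frac{10\,\theta As^{1+\alpha}}{1-\alpha}I\right)\leq f(x)\quad\text{for}\quad t(1-t)\leq\theta\leq1.
\end{align}
\end{lemm}

\begin{proof}
By Lemma \ref{Smooth}, choose a smooth subsolution $v<u$ on $\overline B_{3/4}$ such that $Q_v>G$ for some triple. We have
\begin{align*}
Q_v\leq Q_u-\frac{\min(u-v)}{t(1-t)s},
\end{align*}
and $Q_u$ is bounded. Hence $Q_v-G$ attains a maximum $c>0$ at a triple with $|x-x_0|<r$ and $s<s_0$. At this triple, let $M_i=D^2v(y_i)$ and $ms=Q_v=G+c$. Then
\begin{align}\label{qp}
q-p=m-G_s>\frac Gs-G_s>(1-\alpha)As^{\alpha-1}|x-x_0|^2\geq0.
\end{align}

{\bf Step 1}: moving the endpoints.

Keep $x$ and $t$ fixed, and take $x+(1-t)\xi$ and $x-t\xi$ as endpoints. Since $G$ is concave in $s$, it lies below its tangent line. For $\xi$ near $se$ we obtain
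\begin{align*}
\frac{v(x+(1-t)\xi)}{1-t}+\frac{v(x-t\xi)}{t}-\frac{u(x)}{t(1-t)}\leq s(m-G_s)|\xi|+G_s|\xi|^2,
\end{align*}
with equality at $\xi=se$. Comparing first and second derivatives gives
\begin{align}\label{first}
Dv(y_1)-Dv(y_2)=qse,\qquad N\leq p\,e\otimes e+q(I-e\otimes e)\leq qI.
\end{align}

{\bf Step 2}: sliding the middle point.

For small $\zeta\in\mathbb{R}^n$ and $\tau\in\mathbb{R}$, put $h=\zeta-\tau e$ and $t'=t+\tau/s$. The triple $(y_1+h,y_2+h,t')$ has length $s$ and middle point $x+\zeta$. By maximality, $u(x+\zeta)\geq W(\zeta,\tau)$, with equality at $(0,0)$, where
\begin{align*}
W(\zeta,\tau)=t'v(y_1+h)+(1-t')v(y_2+h)-t'(1-t')s\big(G(s,x+\zeta)+c\big).
\end{align*}
Note that $t'(1-t')=t(1-t)+(1-2t)\tau/s-\tau^2/s^2$. Let $d=(2t-1)D_xG$ and $z=qe-Me$. By \eqref{first}, the quadratic part of the Taylor expansion of $W$ is
\begin{align*}
&\tfrac12\<Mh,h\>+q\tau\<e,h\>+m\tau^2+\tau\<d,\zeta\>-t(1-t)As^{1+\alpha}|\zeta|^2\\
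&\quad=\tfrac12\<M\zeta,\zeta\>+\tau\<z+d,\zeta\>-\tfrac12\big(p-\<Me,e\>\big)\tau^2-t(1-t)As^{1+\alpha}|\zeta|^2.
\end{align*}
Since $W(0,\tau)\leq W(0,0)$, we get $\<Me,e\>\leq p$. Thus $Z$ and $P$ are defined by \eqref{P}, and $p-\<Me,e\>\leq Z$.

Now take $\tau=\theta\<z,\zeta\>/Z$. The function $\varphi(x+\zeta)=W(\zeta,\tau)$ is smooth and touches $u$ from below at $x$. Using $t(1-t)\leq\theta\leq1$ and the Cauchy inequality,
\begin{align*}
\<D^2\varphi(x)\zeta,\zeta\>\geq&\ \<M\zeta,\zeta\>+(2\theta-\theta^2)\frac{\<z,\zeta\>^2}{Z}+2\theta\frac{\<z,\zeta\>\<d,\zeta\>}{Z}-2\theta As^{1+\alpha}|\zeta|^2\\
\geq&\ \<M\zeta,\zeta\>+\frac\theta2\<P\zeta,\zeta\>-2\theta\left(\frac{|d|^2}{Z}+As^{1+\alpha}\right)|\zeta|^2.
\end{align*}
We have $|d|\leq2As^\alpha|x-x_0|$ and $Z\geq q-p$. So \eqref{qp} gives
\begin{align*}
\frac{|d|^2}{Z}\leq\frac{4As^{1+\alpha}}{1-\alpha}.
\end{align*}
Since $F$ is nondecreasing and $F(D^2\varphi(x))\leq f(x)$, inequality \eqref{key} follows.
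\end{proof}

\section{Proof of Theorem \ref{Main} and Theorem \ref{Threshold}}

We first prove an estimate for an arbitrary Dini modulus. Suppose that $|f(x)-f(y)|\leq\mu(|x-y|)$, where $\mu$ is continuous and nondecreasing on $[0,\infty)$ and $\int_0^1\mu(s)\frac{ds}{s}<\infty$. Given $L>0$, put
\begin{align}\label{mu}
A=\frac{2L}{r^2},\quad \mu_1(s)=\mu(s)+10As,\quad \hat\mu(s)=5\mu_1(s)+5\int_0^s\frac{\mu_1(\tau)}{\tau}d\tau.
\end{align}
The function $\hat\mu$ is an increasing homeomorphism of $[0,\infty)$. By Fubini's theorem,
\begin{align}\label{mean}
\hat\mu(s)-\frac1s\int_0^s\hat\mu=5\mu_1(s).
\end{align}

\begin{prop}\label{Dini}
Assume \eqref{H1}. Let $u$ be a viscosity solution of \eqref{eq} with Lipschitz constant at most $L$ in $B_{3/4}$. Let $T>0$ and $\omega(\lambda)=\int_\lambda^T\phi$. If
\begin{align}\label{cond}
\int_0^T\min\big\{r,\hat\mu^{-1}(\omega(\lambda))\big\}\,d\lambda\geq4L,
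\end{align}
then $u-\frac T2|x|^2$ is concave in $B_{1/2}$.
\end{prop}

\begin{proof}
The function $\omega$ is convex and strictly decreasing on $[0,T]$. Let $s_0=\min\{r,\hat\mu^{-1}(\omega(0))\}$, and for $0\leq s\leq s_0$ define
\begin{align*}
p(s)=\omega^{-1}(\hat\mu(s)),\quad g(s)=\frac12\int_0^sp.
\end{align*}
Then $p$ is continuous, nonnegative and strictly decreasing, with $p(0)=T$. Hence $g$ is concave, $0\leq g(s)\leq\frac T2s$, and $g(s)>sg'(s)$ for $s>0$. By the layer cake formula, $2g(s_0)$ equals the left side of \eqref{cond}. So $g(s_0)\geq2L$.

Fix $x_0\in B_{1/2}$, and define $G$ by \eqref{G} with $\alpha=0$ and $A$ as in \eqref{mu}. Since $Q_u\leq2L$, we have $Q_u\leq G$ when $|x-x_0|=r$ or $s=s_0$. Suppose that $Q_u>G$ for some triple, and apply Lemma \ref{Three} with $\theta=1$. By concavity,
\begin{align*}
F(M)\geq tf(y_1)+(1-t)f(y_2)\geq f(x)-\mu(s).
\end{align*}
Combining \eqref{key} with Lemma \ref{Gain}(1),(2) and Lemma \ref{Rank}, we find
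\begin{align}\label{upper}
\frac12\int_p^q\phi\leq10As+\mu(s)=\mu_1(s).
\end{align}

On the other hand, $p=p(s)$ and
\begin{align*}
q\geq g'(s)+\frac{g(s)}{s}=\frac12p(s)+\frac1{2s}\int_0^sp=:\bar q,
\end{align*}
where $p\leq\bar q\leq T$. Jensen's inequality gives $\omega(\bar q)\leq\frac12\hat\mu(s)+\frac1{2s}\int_0^s\hat\mu$. By \eqref{mean},
\begin{align*}
\int_p^q\phi\geq\omega(p)-\omega(\bar q)\geq\frac52\mu_1(s).
\end{align*}
This contradicts \eqref{upper}. Therefore $Q_u\leq G$. At $x=x_0$ this says $Q_u\leq g(s)\leq\frac T2s$, and $x_0\in B_{1/2}$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $u$ is not constant. Let $H=[f]_{C^{0,\beta}}$ and $\mu(s)=Hs^\beta$. By Lemma \ref{Gradient}, we may take $L=C(\osc u+H)/\phi(0)$. For $s\leq r$,
\begin{align*}
\hat\mu(s)\leq Ks^\beta,\quad\text{where}\quad K=5(1+\beta^{-1})(H+10A).
\end{align*}
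By \eqref{div}, there is $T$ such that
\begin{align}\label{T}
\int_0^T\big(\lambda\phi(\lambda)\big)^{1/\beta}d\lambda=8L(2K)^{1/\beta}.
\end{align}
We check \eqref{cond}. Its integrand is at least $\min\{r,(\omega(\lambda)/K)^{1/\beta}\}$, and
\begin{align*}
\omega(\lambda/2)\geq\tfrac12\lambda\phi(\lambda)\quad\text{for}\quad 0\leq\lambda\leq T.
\end{align*}

{\bf Case 1}: $\lambda\phi(\lambda)<2Kr^\beta$ for all $\lambda\in[0,T]$.

The integral in \eqref{cond} over $[0,T/2]$ is then at least
\begin{align*}
\frac12\int_0^T\left(\frac{\lambda\phi(\lambda)}{2K}\right)^{1/\beta}d\lambda=4L.
\end{align*}

{\bf Case 2}: $\lambda_0\phi(\lambda_0)\geq2Kr^\beta$ for some $\lambda_0\in[0,T]$.

Then $\omega\geq Kr^\beta$ on $[0,\lambda_0/2]$. Since $\phi\leq1$, we also have $\lambda_0\geq2Kr\geq8L/r$. So the integral in \eqref{cond} is at least $r\lambda_0/2\geq4L$.

\smallskip

By Proposition \ref{Dini} and Lemma \ref{EK}, $u\in C^{2,\delta}_{loc}(B_{1/2})$ and $D^2u\leq TI$ there. Estimate \eqref{est} follows from \eqref{T}.
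\end{proof}

\begin{proof}[Proof of Theorem \ref{Threshold}]
There is a constant $H$ such that, for all triples in $B_{3/4}$,
\begin{align}\label{fH}
|tf(y_1)+(1-t)f(y_2)-f(x)|\leq Ht(1-t)s^{1+\alpha}.
\end{align}
Below, $c$ and $C$ denote positive constants depending only on $\kappa$ and $\gamma$. Let $\varepsilon>0$ be small, to be fixed in terms of $\kappa,\gamma$ and $H$. By \eqref{little}, we can choose $s_0\leq r$ so small that
\begin{align*}
Q_u\leq\varepsilon s^\alpha\quad\text{for}\quad s\leq s_0,\qquad T:=\varepsilon s_0^{\alpha-1}\geq1.
\end{align*}
Fix $x_0\in B_{1/2}$, and define $G$ by \eqref{G} with
\begin{align*}
A=\frac{\varepsilon}{r^2},\quad g(s)=Ts\left(2-\frac{s}{s_0}\right).
\end{align*}
Then $Q_u\leq G$ when $|x-x_0|=r$ or $s=s_0$. Suppose that $Q_u>G$ for some triple, and apply Lemma \ref{Three}.

We first bound $q-p$ from below. We have $T\leq g/s<m\leq\varepsilon s^{\alpha-1}$ and $0\leq G_s<m$. Hence $q\leq2m$ and $q-p\leq m$. Moreover, $G_s\leq g'+\alpha(m-g/s)$, so
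\begin{align*}
q-p=m-G_s\geq\Big(\frac gs-g'\Big)+(1-\alpha)\Big(m-\frac gs\Big)\geq\frac{Ts}{s_0}+(1-\alpha)(m-2T)^+.
\end{align*}
Observe that $(1-\alpha)(\gamma-1)=1+\alpha$. If $m\geq3T$, then
\begin{align*}
(q-p)m^{-\gamma}\geq cm^{1-\gamma}\geq c\varepsilon^{1-\gamma}s^{1+\alpha}.
\end{align*}
If $m<3T$, then $(q-p)m^{-\gamma}\geq cT^{1-\gamma}s/s_0=c\varepsilon^{1-\gamma}s_0^\alpha s$. In both cases,
\begin{align}\label{lower}
(q-p)m^{-\gamma}\geq c\varepsilon^{1-\gamma}s^{1+\alpha}.
\end{align}

We have no upper bound for $M$, so we apply \eqref{H2} to $N$ instead. After interchanging $y_1$ and $y_2$ if necessary, $t\leq\frac12$. With $\theta=t/(1-t)$,
\begin{align*}
M=\theta N+(1-\theta)M_2,\quad t(1-t)\leq\theta\leq1.
\end{align*}
Let $P'$ be the multiple of $P$ with trace $\frac12(q-p)$. By Lemma \ref{Rank}, $P'\leq\frac12P$. Also $N+P'\leq3mI$ and $m\geq1$. Since $F(N)\geq(1-t)f(y_1)+tf(y_2)$, Lemma \ref{Gain}(3) and \eqref{lower} give
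\begin{align*}
F(N+P'-bI)\geq(1-t)f(y_1)+tf(y_2),\quad\text{where}\quad b=c\varepsilon^{1-\gamma}s^{1+\alpha}.
\end{align*}
Taking a convex combination with $M_2$, we obtain
\begin{align*}
F(M+\theta P'-\theta bI)\geq tf(y_1)+(1-t)f(y_2).
\end{align*}
On the other hand, \eqref{key} gives $F(M+\theta P'-C\theta\varepsilon s^{1+\alpha}I)\leq f(x)$. By Lemma \ref{Gain}(1) and \eqref{fH},
\begin{align*}
\theta b\leq\theta(C\varepsilon+H)s^{1+\alpha},\quad\text{that is,}\quad c\varepsilon^{1-\gamma}\leq C\varepsilon+H.
\end{align*}
This is false for small $\varepsilon$. Hence $Q_u\leq G$, and $Q_u\leq2Ts$ at $x=x_0$. So $u-2T|x|^2$ is concave in $B_{1/2}$, and Lemma \ref{EK} completes the proof.
\end{proof}

\section{Hessian quotient equation}

Let $d=k-l$ and $F=(\sigma_k/\sigma_l)^{1/d}$ on the cone $\Gamma_k$. It is well known that $F$ is concave, elliptic and homogeneous of degree one, and that it tends to zero on $\partial\Gamma_k$. So a constant multiple of $F$ satisfies our standing assumptions for every compact interval $J\subset(0,\infty)$.

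The first inequality below is known, see \cite{QY,LW3}. We prove it together with the second. We write $(\lambda|i)$ for the vector $\lambda$ with its $i$-th component removed.

\begin{lemm}\label{Structure}
Let $\lambda\in\Gamma_k$ with $\lambda_1\geq\cdots\geq\lambda_n$, and let $\nu_i=F_i/\sum_jF_j$. There is $c=c(n)>0$ such that, for all $i$,
\begin{align*}
\nu_i\geq c\Big(1+\frac{\lambda_i^+}{F}\Big)^{-2}\quad\text{if}\quad d\leq2,\qquad \nu_i\geq c\Big(\frac{F}{\lambda_1}\Big)^{d}\quad\text{if}\quad d\geq2.
\end{align*}
\end{lemm}

\begin{proof}
For $1\leq j\leq k$, let $R_j=\sigma_j/\sigma_{j-1}$, so that $F^d=R_{l+1}\cdots R_k$. Newton's inequalities give $R_k\leq R_j$ and
\begin{align}\label{R}
\partial_iR_j=\frac{\sigma_{j-1}(\lambda|i)^2-\sigma_j(\lambda|i)\sigma_{j-2}(\lambda|i)}{\sigma_{j-1}^2}\geq c\,\frac{\sigma_{j-1}(\lambda|i)^2}{\sigma_{j-1}^2}.
\end{align}
Also $\sum_i\partial_iR_j\leq n$. Hence $\sum_i\partial_i\log F^d\leq n^2/R_k$, and
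\begin{align}\label{nu0}
\nu_i\geq c\,\frac{R_k}{R_j}\,\partial_iR_j,\quad l<j\leq k.
\end{align}

For $j\geq2$, $R_j$ increases to $R_{j-1}(\lambda|i)$ as $\lambda_i\to\infty$. Thus $R_j\leq R_{j-1}(\lambda|i)$. Iterating this,
\begin{align*}
R_j\leq\lambda_j+\cdots+\lambda_n\leq n\lambda_j.
\end{align*}
It also follows that
\begin{align*}
\frac{\sigma_{j-1}}{\sigma_{j-1}(\lambda|i)}=1+\frac{\lambda_i}{R_{j-1}(\lambda|i)}\leq1+\frac{\lambda_i^+}{R_j}.
\end{align*}
By \eqref{R} and \eqref{nu0}, and by $\partial_iR_1=1$ when $j=1$,
\begin{align}\label{nu}
\nu_i\geq c\,\frac{R_kR_j}{(R_j+\lambda_i^+)^2},\quad l<j\leq k.
\end{align}

If $d=1$, take $j=k$ in \eqref{nu}. If $d\geq2$, take $j=l+1$. Since every $R_j$ is at most $n\lambda_1$, we get $\nu_i\geq cR_kR_{l+1}\lambda_1^{-2}\geq cF^d\lambda_1^{-d}$.

It remains to prove the first inequality for $d=2$. For $i<k$ we have $R_{k-1}\leq n\lambda_i$, so \eqref{nu} with $j=k-1$ gives $\nu_i\geq cF^2\lambda_i^{-2}$. For $i\geq k$, the inequality of Lin and Trudinger \cite{LT} states that $\sigma_{k-1}(\lambda|i)\geq c\sigma_{k-1}$. Then \eqref{R} and \eqref{nu0} with $j=k$ give $\nu_i\geq c$.
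\end{proof}

\begin{proof}[Proof of Corollary \ref{Quotient}]
If $d\leq2$, then \eqref{H1} holds with $\phi(t)=c(1+t^+)^{-2}$, where $c=c(n,\min f)$. Since $\Delta u>0$, we have $|D^2u|\leq C(n)\lambda_1$. So Theorem \ref{Main} with $\beta=1$ gives the estimate in (1).

If $f$ is log-Lipschitz, then $\hat\mu(s)\leq Cs\log(1/s)$ for $s\leq r$. As $T\to\infty$, the left side of \eqref{cond} increases to
\begin{align*}
\int_0^r\Big(\frac{c}{\hat\mu(s)}-1\Big)^+ds=\infty.
\end{align*}
Thus Lemma \ref{Gradient}, Proposition \ref{Dini} and Lemma \ref{EK} apply.

For every $d$, Lemma \ref{Structure} gives \eqref{H2} with $\gamma=\max\{d,2\}$. Hence (2) follows from Theorem \ref{Threshold}. In the complex case, we regard the operator as a function of the real Hessian $M$. Its gradient has the eigenvalues $F_i/4$, each taken twice, and the eigenvalues of the complex Hessian are at most $\lambda_1(M)/2$. So \eqref{H2} holds with the same $\gamma$.
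\end{proof}

\begin{rema}
The following operators are in general not rotation invariant. After normalization, both satisfy \eqref{H1} with $\phi(t)=c(1+t^+)^{-2}$ for compact $J\subset(0,\infty)$. Theorem \ref{Main} therefore applies to them with Lipschitz $f$.

(a) Let $\mathcal{B}$ be a compact set of positive definite matrices, and for $M>0$ let
\begin{align*}
F(M)=\min_{B\in\mathcal{B}}\frac{1}{\tr(BM^{-1})}.
\end{align*}
For $\mathcal{B}=\{I\}$ this is $\sigma_n/\sigma_{n-1}$. With a minimizing $B$, we can take $F'=F^2M^{-1}BM^{-1}$. This matrix is comparable to $F^2M^{-2}$, and it is bounded because $M\geq cFI$.

(b) Let $\mathcal{Q}$ be a quadratic form on $\mathcal{S}$ of signature $(+,-,\dots,-)$ which is positive on positive definite matrices and vanishes on matrices of rank one. By Alexandrov's inequality and its equality case, the mixed discriminant $D(M,M,B_3,\dots,B_n)$ with $B_i>0$ is such a form. Normalize $\mathcal{Q}(I)=1$, and let $F=\sqrt{\mathcal{Q}}$ on the component $\Gamma$ of $\{\mathcal{Q}>0\}$ containing $I$.

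On $\overline\Gamma$, $\mathcal{Q}(M,I)$ is comparable to $|M|$. Write $\hat M=M/\mathcal{Q}(M,I)$, and let $E=e\otimes e$ with $|e|=1$. Since $\hat M-\hat E$ is $\mathcal{Q}$-orthogonal to $I$, for $F(M)\in J$ we have
\begin{align*}
\frac{\<F'e,e\>}{\tr F'}\geq c\,\mathcal{Q}(\hat M,\hat E)=\frac c2\big(\mathcal{Q}(\hat M)-\mathcal{Q}(\hat M-\hat E)\big)\geq c'\big(|M|^{-2}+|\hat M-\hat E|^2\big).
\end{align*}
Write $\hat E=bE$, where $b$ is comparable to $1$. Let $\Pi$ be the projection onto the eigenspaces of $\hat M$ with eigenvalues at most $b/2$. From $(\hat M-bI)e=(\hat M-\hat E)e$ we get $|\Pi e|\leq C|\hat M-\hat E|$. The remaining eigenvalues of $M$ are at least $c|M|$. So $\<(I+M^+)^{-2}e,e\>\leq C(|\hat M-\hat E|^2+|M|^{-2})$, which proves \eqref{H1}.
\end{rema}

\section{Singular solution}

The next proposition applies to each single operator. It shows that \eqref{H1} and \eqref{div} are a uniform version of a condition which is necessary along rays of rank one.

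\begin{prop}\label{Ray}
Let $0<\beta\leq1$, $M_0\in\Gamma$ and $|e|=1$. Suppose that $h(t)=F(M_0+te\otimes e)$ is strictly increasing for $t\geq0$, and that
\begin{align*}
\int_1^\infty\big(th'(t)\big)^{1/\beta}dt<\infty.
\end{align*}
Then $h(\infty)<\infty$, and the equation $F(D^2u)=h(\infty)-|\<x,e\>|^\beta$ has a $C^1$ viscosity solution near the origin which is not $C^{1,1}$ in any neighborhood of the origin.
\end{prop}

\begin{proof}
Let $\omega(t)=\int_t^\infty h'$. By Hardy's inequality,
\begin{align*}
\int_1^\infty\omega(t)^{1/\beta}dt\leq\beta^{-1/\beta}\int_1^\infty\big(th'(t)\big)^{1/\beta}dt<\infty.
\end{align*}
So $h(\infty)$ is finite, and $\omega=h(\infty)-h$ decreases strictly to zero. For $0<|s|<s_1=\omega(0)^{1/\beta}$, put $w(s)=\omega^{-1}(|s|^\beta)$. Then $w(s)\to\infty$ as $s\to0$, while
\begin{align*}
\int_0^{s_1}w\,ds=\int_0^\infty\omega^{1/\beta}dt<\infty.
\end{align*}
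Let $U''=w$ with $U(0)=U'(0)=0$, and define
\begin{align*}
u(x)=\tfrac12\<M_0x,x\>+U(\<x,e\>).
\end{align*}
This function is $C^1$ but not $C^{1,1}$ near the origin. It solves the equation classically where $\<x,e\>\neq0$.

At a point with $\<x,e\>=0$, no $C^2$ function touches $u$ from above, because $U(s)/s^2\to\infty$. If $\varphi$ touches $u$ from below there, then $D^2\varphi\leq M_0$ on $e^\perp$. Hence, for each $\eta>0$, we have $D^2\varphi-\eta I\leq M_0+te\otimes e$ for large $t$. So $F(D^2\varphi-\eta I)\leq h(\infty)$. If $D^2\varphi\in\Gamma$, we let $\eta\to0$; otherwise $F(D^2\varphi)=-\infty$. In both cases $F(D^2\varphi)\leq h(\infty)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Singular}]
By Hardy's inequality as above, $\Phi(\infty)<\infty$. Choose $t_0$ with $n\Phi(t_0)=\Phi(\infty)$, and let
\begin{align*}
F(M)=\frac{1}{\phi(t_0)}\sum_i\Phi(\lambda_i),\quad \Gamma=\mathcal{S},\quad a=\frac{\Phi(\infty)}{\phi(t_0)},\quad J=[a-1,a].
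\end{align*}
Then $F$ is concave and rotation invariant, $J\subset F(\mathcal{S})$, and $F'(M)=\phi(M)/\phi(t_0)$. If $F(M)\in J$, then $\lambda_n\leq t_0$, which gives \eqref{H0}. Since $\tr F'\leq n/\phi(t_0)$, condition \eqref{H1} holds with $\phi/n$.

Proposition \ref{Ray} applies with $M_0=0$ and $h=\Phi/\phi(t_0)$. If $u$ is the resulting solution and $\rho>0$ is small, then $\rho^{-2}u(\rho x)$ is a singular solution of \eqref{eq} with $f=a-\rho^\beta|\<x,e\>|^\beta$.
\end{proof}

\begin{rema}\label{sharp}
Let $\gamma>2$, $\alpha=1-\frac2\gamma$ and $\phi(t)=(1+t^+)^{-\gamma}$. The operator just constructed satisfies \eqref{H2}. Repeating the construction with $|s|^{1+\alpha}$ in place of $|s|^\beta$, we get $w(s)=c|s|^{\alpha-1}-1$. This gives a solution in $C^{1,\alpha}\setminus C^{1,1}$ with $f\in C^{1,\alpha}$. Hence \eqref{little} cannot be weakened to $u\in C^{1,\alpha}$.
\end{rema}

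\end{document}
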